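\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\YY}{\mathcal{Y}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\qa}{\mathsf{a}}
\newcommand{\snc}{\mathrm{snc}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\ad}{\operatorname{ad}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\begin{document}

\title[Flops, Fedosov connections and quantum function fields]{Flops, Fedosov connections and quantum function fields of log symplectic varieties}
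\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
M.~Kontsevich observed that, under suitable conditions, the quantization of a projective Poisson variety produces a skew field which deforms its function field. This skew field is built from a chosen projective model. In this paper, combining the minimal model program with Fedosov connections, we prove that for log symplectic varieties of any dimension with $h^{0,1}=h^{0,2}=0$ it is a birational invariant, and that birational symplectomorphisms act on it functorially. The result covers singular varieties and varieties with no log-canonical coordinates, such as the symmetric powers of the plane with a smooth cubic as boundary.
\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

Since the work of Fedosov and Kontsevich, one knows how to deform the functions on a Poisson manifold into a noncommutative algebra over $\C[[\hbar]]$. For the function field $K$ of an algebraic variety this gives a star product on $K((\hbar))$. The resulting skew field is much too large to be a noncommutative function field, because the denominators of its elements may grow arbitrarily with the order in $\hbar$. In \cite{Ko1}, Kontsevich explained how a projective model $X$ with $H^1(\OO_X)=H^2(\OO_X)=0$ leads to algebras of polynomial growth. Their fractions form a smaller skew field, which we call the \emph{quantum function field} of $X$. For a toric variety it is the skew field of a quantum torus.

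The subject of this paper is the birational invariance problem left open by this construction: does the quantum function field depend on $X$, or only on the Poisson field $K$? In dimension two, birational Poisson maps factor into blow-ups and blow-downs, and these have noncommutative versions \cite{VdB,PV,Ra}. In higher dimension one can quantize maps given by explicit formulas, such as cluster transformations \cite{BZ,FG}, and one can compare the crepant partial resolutions of a single conical symplectic singularity \cite{BPW,Lo}. We know of no earlier result for arbitrary birational maps in dimension greater than two.

The methods for surfaces do not carry over, for two reasons: (1) the Poisson structure usually acquires poles on a common resolution of two models, as it already does for a Mukai flop, and (2) a quantization is unique only where $H^1(\OO)$ vanishes, which in general fails on the open set common to the two models. We answer the first point by replacing the resolution with a chain of flops between singular models. The second then becomes manageable because the common open set of a \emph{single} flop does have vanishing $H^1(\OO)$.

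Our setting is that of \emph{log symplectic varieties}: projective log canonical pairs $(X,D)$ with a symplectic form having logarithmic poles along $D$. The chains of flops come from the minimal model program \cite{BCHM,Bi}, in the spirit of Kawamata \cite{Kaw}. We show that every model in such a chain is a log symplectic orbifold outside a subset of codimension four. Discarding such a subset and arguing by depth is a method due to Namikawa \cite{Na} and Losev \cite{Lo} for symplectic singularities. On these orbifolds we use Fedosov's construction \cite{Fe}, in the Lie algebroid form of Nest and Tsygan \cite{NT} and glued in the manner of \cite{Ko1,BK}. The quantization is normalized by requiring the Fedosov curvature to be the symplectic form itself.

Here are the main results. Let $(K,\omega)$ be the function field of a log symplectic variety, with $h^{0,1}=h^{0,2}=0$. This condition holds for example if the variety is rationally connected. We single out a class of \emph{regular} models. They always exist, and they include all smooth models with simple normal crossings boundary. Each has a quantum function field $K_\hbar(X)$. Our main Theorem~\ref{T:main} gives canonical isomorphisms $K_\hbar(X)\cong K_\hbar(X')$ between any two of them, compatible with composition. Thus there is a skew field $K_\hbar$ which depends only on $(K,\omega)$. By Corollary~\ref{C:action}, the whole group of birational symplectomorphisms acts on it by automorphisms lifting the action on $K$. The proof uses neither coordinates nor generators for this group.

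Two limits of the theorem should be stated. It does not cover degenerate Poisson structures or symplectic forms with poles of higher order, and for those the problem remains open. Also, all our skew fields are defined over $\C((\hbar))$. In particular, for tori we obtain the action conjectured in \cite{Ko2} only in its formal version, with $q=e^\hbar$.

The paper proceeds as follows. Section~\ref{S:geometry} contains the birational geometry of log symplectic varieties. Section~\ref{S:Fedosov} sets up quantizations of log symplectic orbifolds and of their line bundles. In Section~\ref{S:fields} we define quantum function fields and prove their invariance. Section~\ref{S:examples} gives examples. Two local statements are proved in the Appendices.

\section{Log symplectic varieties}\label{S:geometry}

No quantization appears in this section. We introduce the models we will use, connect them by flops and describe their singularities. All varieties are complex and irreducible, and we follow the terminology of \cite{KM}.

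\subsection{Basic definitions}
An open subset is \emph{big} if its complement has codimension at least two. If $X$ is normal and $D$ is a reduced divisor, let $X_\snc$ be the largest open set on which $X$ is smooth and $D$ has simple normal crossings. It is big.

\begin{definition}
A \emph{log symplectic variety} is a triple $(X,D,\omega)$ where
\begin{enumerate}
\item $X$ is a normal projective variety of dimension $d=2n>0$ and $D$ is a reduced divisor, called the boundary,
\item $\omega$ is a closed nondegenerate section of $\Omega^2(\log D)$ over $X_\snc$, so that $\omega^n$ trivializes $K_X+D$,
\item the pair $(X,D)$ is log canonical.
\end{enumerate}
We call $(K,\omega)$, with $K=\C(X)$, a \emph{log symplectic field}. A \emph{model} of $(K,\omega)$ is a log symplectic variety with function field $K$ and form $\omega$.
\end{definition}

Fix such a field. We identify a prime divisor on a normal variety with function field $K$ with its valuation. For such a divisor $F$ set
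$$a(F)=1+\ord_F(\omega^n).$$
This is the log discrepancy of $F$ with respect to every model, so it is a nonnegative integer. If $a(F)=0$ then $F$ is an \emph{lc place}, and its center on a model is an \emph{lc center}. We say that $F$ is \emph{admissible} if it is an lc place, or if $\omega$ is regular and nondegenerate at its generic point.

We will use the extension theorem \cite[Theorem 1.5]{GKKP}: on a log resolution of a log canonical pair, a form which is logarithmic on the snc locus of the pair has at most logarithmic poles, and has no poles over the klt locus.

\begin{lemma}\label{L:model}
A normal projective variety $Y$ with function field $K$ is a model if and only if all its prime divisors are admissible. Its boundary is then the sum $D_Y$ of the lc places lying on $Y$.
\end{lemma}
\begin{proof}
The condition is clearly necessary. Along an lc place, $\omega$ has a logarithmic pole by the extension theorem and $\omega^n$ has a simple pole, so $\omega$ is nondegenerate as a logarithmic form. Hence, if all divisors of $Y$ are admissible, $\omega$ is a nondegenerate logarithmic form in codimension one, and therefore on $Y_\snc$. The log discrepancies of $(Y,D_Y)$ are the numbers $a(F)\geq0$.
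\end{proof}

\begin{definition}
A model $X$ is \emph{good} if it is $\Q$-factorial and dlt. The latter means that every lc center meets $X_\snc$. A good model is \emph{regular} if $X\setminus X_\snc$ has codimension at least three.
\end{definition}

A smooth model with simple normal crossings boundary is regular. A good model $X$ has rational singularities, and $\OO_X(L)$ is Cohen--Macaulay for every Weil divisor $L$, see \cite[5.22 and 5.25]{KM}.

\subsection{Flops}
By a \emph{flop} between good models $Y$ and $Y^+$ we mean birational morphisms $Y\to Z\leftarrow Y^+$ such that $Z$ is a projective variety with rational singularities, no divisor is contracted, and both morphisms are isomorphisms over the complement of a closed subset of codimension at least three in $Z$.

\begin{proposition}\label{P:flops}
Let $X$ and $X'$ be models and let $\mathsf S$ be a finite set of admissible divisors. There are good models $Y$, $Y'$ with birational morphisms $Y\to X$, $Y'\to X'$ such that:
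\begin{enumerate}
\item $Y$ and $Y'$ have the same prime divisors, namely those of $X$, those of $X'$, the members of $\mathsf S$ and some lc places,
\item $Y$ and $Y'$ are joined by a finite chain of flops between good models.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $M$ be a common log resolution of $X$ and $X'$ which carries the members of $\mathsf S$. We may assume that the boundaries and all the exceptional divisors together have simple normal crossings. Let $D_M$ be the sum of the lc places on $M$. Let $E=\sum a(F)F$, where $F$ runs over the prime divisors of $M$ which are not lc places, do not belong to $\mathsf S$, and lie on neither $X$ nor $X'$. Then
$$K_M+D_M+E_{\mathrm{red}}\sim E .$$
The divisor $E$ is effective and exceptional over $X$. By \cite[Theorem 1.8]{Bi}, the minimal model program over $X$ for the dlt pair $(M,D_M+E_{\mathrm{red}})$, with scaling of an ample divisor, terminates and contracts $E$. Each step is negative on $E$, so it leaves $V=M\setminus E$ unchanged. We obtain a $\Q$-factorial variety $Y\to X$ containing $V$ as a big open set. In the same way we obtain $Y'\to X'$. This proves (1), and $Y$, $Y'$ are models by Lemma~\ref{L:model}.

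The center on $M$ of an lc place is a stratum of $D_M$. No stratum lies in $E$, so this center meets $V$. It follows that every $\Q$-factorial projective variety containing $V$ as a big open set is a good model.

To prove (2), we use the same letter for a divisor and its birational transforms. Choose $L$ ample on $Y'$, and an ample $\Q$-divisor $A$ on $Y$ so small that $L-A$ is ample on $Y'$. Choose an effective $G\sim_\Q L-A$ which contains no lc center of $Y'$, and so none of $Y$. For $0<\epsilon'\ll\epsilon\ll1$, the divisor $\epsilon A+\epsilon'D_Y$ is ample on $Y$. If $A'$ is a general effective $\Q$-divisor in its class, then
$$\Theta=(1-\epsilon')D_Y+\epsilon G+A'$$
is a big klt boundary on $Y$ with $K_Y+\Theta\sim_\Q\epsilon L$. By \cite[Corollary 1.4.2]{BCHM}, the minimal model program with scaling for $(Y,\Theta)$ terminates.

The stable base locus of $L$ is disjoint from $V$ at every stage. So each step leaves $V$ unchanged, and is a flip $Y_i\to Z_i\leftarrow Y_{i+1}$ between good models. The variety $Z_i$ has rational singularities by Kawamata--Viehweg vanishing. The exceptional locus of $Y_i\to Z_i$ has codimension at least two and positive-dimensional fibers, so its image has codimension at least three. Thus each step is a flop in our sense. On the last model $L$ is semiample and defines a small birational morphism to $Y'$. This is an isomorphism because $Y'$ is $\Q$-factorial.
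\end{proof}

\subsection{The orbifold of a good model}
A flop may create singularities. The next theorem says that the symplectic form keeps them mild.

\begin{theorem}\label{T:local}
Let $(X,D,\omega)$ be a good model.
\begin{enumerate}
\item There is an open set $X^\circ\supset X_\snc$, with complement of codimension at least four, which is analytically locally of the form $B/\Gamma$. Here $B$ is a manifold, $\Gamma$ is a finite group acting freely in codimension one, and the preimage of $D$ in $B$ has normal crossings.
\item No component of codimension two of $X\setminus X_\snc$ is contained in $D$.
\end{enumerate}
\end{theorem}
The proof is given in Appendix~\ref{A:local}.

\begin{corollary}\label{C:regular}
Given a model $X$ and a finite set of admissible divisors, there is a regular model which carries these divisors and all the divisors of $X$.
\end{corollary}
\begin{proof}
Proposition~\ref{P:flops} gives a good model $Y$ which carries them. Its interior $U=Y\setminus D_Y$ is klt. So the set $\mathsf S$ of exceptional divisors over $U$ with $a(F)=1$ is finite \cite[2.36]{KM}. They are admissible by the extension theorem. Apply Proposition~\ref{P:flops} to $Y$, $Y$ and $\mathsf S$, to get $Y_1\to Y$. The preimage of $D_Y$ has pure codimension one, and its components are exactly the lc places on $Y_1$. So the interior of $Y_1$ is the preimage of $U$. It is terminal by the choice of $\mathsf S$, hence smooth in codimension two. By Theorem~\ref{T:local}(2), $Y_1$ is regular.
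\end{proof}

A variety with quotient singularities is the coarse space of a canonical smooth Deligne--Mumford stack, isomorphic to it over the smooth locus \cite[\S2]{Vi}. We write $\XX$ for the stack of $X^\circ$. The form $\omega$ is a nondegenerate logarithmic form on $\XX$, since it is one in codimension one. Weil divisors on $X$ are the same as divisors on $\XX$.

We will repeatedly use the following consequence of depth. Removing a closed subset of codimension at least $c$ does not change the cohomology in degrees at most $c-2$ of a Cohen--Macaulay sheaf with full support. So if $U\subset X$ is open and $\XX_U$ is the part of $\XX$ over $U$, then for every Weil divisor $L$
\begin{equation}\label{E:depth}
H^i(\XX_U,\OO(L))=H^i(U,\OO_X(L))\qquad\text{for } i\leq2 .
\end{equation}

\section{Fedosov quantizations}\label{S:Fedosov}

In this section $\XX$ is any \emph{log symplectic orbifold}: a smooth separated Deligne--Mumford stack of finite type, with a normal crossings divisor $D$ and a closed nondegenerate logarithmic $2$-form $\omega$. We write $\Omega^p$ for $\Omega^p(\log D)$. Everything we define is compatible with \'etale maps. This is what will allow us to compare different models.

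\subsection{Fedosov forms}
A \emph{chart} is an affine scheme, \'etale over $\XX$, with a symplectic frame $e^1,\dots,e^d$ of $\Omega^1$. If $e_a$ is the dual frame, the Poisson bracket is $\{f,g\}=\sum\pi^{ab}e_a(f)e_b(g)$ for a fixed constant matrix $\pi$. The Weyl algebra $W=\OO[[y^1,\dots,y^d,\hbar]]$ carries the $\OO$-linear Moyal product with $[y^a,y^b]=\hbar\pi^{ab}$. Give $y^a$ degree $1$ and $\hbar$ degree $2$. Let $\delta=\sum e^a\,\partial/\partial y^a$, and let $\gamma_1$ be the $1$-form, linear in $y$, such that $\hbar^{-1}[\gamma_1,\cdot\,]=-\delta$.

A \emph{Fedosov form} is an element $\gamma=\gamma_1+(\text{terms of degree}\geq2)$ of $\Omega^1\otimes W$ such that
\begin{equation}\label{E:MC}
d\gamma+\frac1{2\hbar}[\gamma,\gamma]=\frac1{2\hbar}[\gamma_1,\gamma_1].
\end{equation}
The right hand side is the central closed form $\pm\omega$. So $\nabla=d+\hbar^{-1}[\gamma,\cdot\,]$ satisfies $\nabla^2=0$. Under a change of frame, $\gamma$ transforms as a connection form, where $\mathfrak{sp}_d$ is identified with the quadratic elements of $W$ divided by $\hbar$. Thus the notion does not depend on the frame. A \emph{gauge transformation} is an element $g=\exp(\eta/\hbar)$ with $\eta\in W$ of degree at least $3$. It acts on $W$ by conjugation, and on Fedosov forms by $\gamma\mapsto g\gamma g^{-1}-\hbar\,dg\,g^{-1}$.

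If $\Delta$ is a divisor supported on $D$, then $\nabla$ acts on $W\otimes\OO(\Delta)$. Let $\A(\Delta)$ be the sheaf of flat sections, and put $\A=\A(0)$.

\begin{proposition}\label{P:Fedosov}
On a chart the following statements hold.
\begin{enumerate}
\item Fedosov forms exist, and any two differ by a gauge transformation.
\item Setting $y=0$ is a bijection $\A(\Delta)\to\OO(\Delta)[[\hbar]]$. The sheaf $\A$ is an algebra with $\A/\hbar\A=\OO$, and $\A(\Delta)$ is an $\A$-bimodule, locally free of rank one on the left.
\item If $u\in\A$ and $s\in\A(\Delta)$ reduce to $u_0$ and $s_0$ modulo $\hbar$, then $[u,s]=\hbar s'$ where $s'\in\A(\Delta)$ reduces to $\{u_0,s_0\}$.
\item Gauge transformations induce the identity on $\A(\Delta)/\hbar\A(\Delta)$. The stabilizer of a Fedosov form is the group $1+\hbar\A$.
\end{enumerate}
\end{proposition}
This is essentially contained in \cite{Fe,NT}. We include the proof in Appendix~\ref{A:Fedosov}.

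\subsection{Quantizations and quantized line bundles}
\begin{definition}
A \emph{quantization} $\qa$ of $\XX$ consists of a covering by charts, a Fedosov form on each chart, and gauge transformations relating them on the overlaps and satisfying the cocycle condition. An \emph{isomorphism} of quantizations is a compatible family of gauge transformations on a common refinement.
\end{definition}
A quantization determines sheaves $\A$ and $\A(\Delta)$ on $\XX$. By Proposition~\ref{P:Fedosov}(4), its automorphism group is $1+\hbar\A(\XX)$. A \emph{quantized line bundle} is a left $\A$-module $\LL$, locally free of rank one. We say that it quantizes the line bundle $\LL/\hbar\LL$.

\begin{lemma}\label{L:glue}\
\begin{enumerate}
\item If $H^2(\XX,\OO)=0$, then $\XX$ has a quantization, and every line bundle can be quantized.
\item If $H^1(\XX,\OO)=0$, then any two quantizations of $\XX$ are isomorphic, and so are any two quantizations of the same line bundle.
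\end{enumerate}
\end{lemma}
\begin{proof}
Fix a finite covering by charts. All overlaps are affine, so its \v Cech complex computes the cohomology of $\OO$. Choose Fedosov forms on the charts and gauge transformations $g_{\alpha\beta}$ between them. The products $g_{\alpha\beta}g_{\beta\gamma}g_{\gamma\alpha}$ lie in $1+\hbar^k\A$ for some $k\geq1$. The group $(1+\hbar^k\A)/(1+\hbar^{k+1}\A)$ is $\OO$, and gauge transformations act trivially on it. So the coefficients of $\hbar^k$ form a $2$-cocycle with values in $\OO$. If it is a coboundary, we can correct the $g_{\alpha\beta}$ by elements of $1+\hbar^k\A$ and increase $k$. These corrections converge $\hbar$-adically.

For uniqueness, choose local isomorphisms $g_\alpha$ and treat the $1$-cocycle $g_\alpha g_\beta^{-1}$ in the same way. For line bundles, apply both arguments to lifts of the transition functions to $\A^\times$.
\end{proof}

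\begin{lemma}\label{L:sections}
Let $\FF$ be a quantized line bundle, or the sheaf of homomorphisms between two of them, and let $F=\FF/\hbar\FF$.
\begin{enumerate}
\item Sections of $\FF$ and of $\FF/\hbar^k\FF$ over a big open set extend uniquely to $\XX$.
\item $H^0(\FF)$ is isomorphic to the kernel of a $\C[[\hbar]]$-linear map
$$H^0(F)[[\hbar]]\to H^1(F)[[\hbar]],$$
compatibly with reduction modulo $\hbar$. In particular, if $H^1(F)=0$ then every section of $F$ lifts.
\end{enumerate}
\end{lemma}
\begin{proof}
Locally $\FF\cong F[[\hbar]]$ as a sheaf, which gives (1). For (2), the \v Cech complex of $\FF$ has the form $C[[\hbar]]$, with a differential $\partial_\hbar$ deforming the differential $\partial$ of the \v Cech complex $C$ of $F$. Choose splittings $C^0=H^0(F)\oplus P^0$ and $C^1=\partial P^0\oplus H^1(F)\oplus P^1$. For $h\in H^0(F)[[\hbar]]$ there is a unique $p\in P^0[[\hbar]]$ such that $r=\partial_\hbar(h+p)$ has no component in $\partial P^0[[\hbar]]$. Send $h$ to the $H^1(F)$-component of $r$. If this component vanishes, then the leading term of $r$ is a cocycle in $P^1$, so $r=0$.
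\end{proof}

\section{Quantum function fields}\label{S:fields}

From now on $(K,\omega)$ is a log symplectic field, and we assume that
\begin{equation}\label{E:hyp}
H^1(M,\OO)=H^2(M,\OO)=0
\end{equation}
for a smooth projective variety $M$ with function field $K$. The same vanishing then holds for every projective variety with rational singularities and function field $K$. We first attach a skew field to each good model. We then compare these skew fields along flops and along morphisms.

\subsection{Definition}
Let $X$ be a good model. By \eqref{E:depth} and Lemma~\ref{L:glue}, its orbifold $\XX$ has a quantization $\qa_X$, unique up to isomorphism. Denote its sheaf of algebras by $\A_X$. Every Weil divisor has a quantization, also unique up to isomorphism. Since $H^0(\XX,\OO)=\C$, Lemma~\ref{L:sections} gives:
\begin{equation}\label{E:rigid}
\text{\emph{the automorphisms of $\qa_X$ over a big open set are the scalars }}1+\hbar\C[[\hbar]].
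\end{equation}
These act trivially on $\A_X$, so $\A_X$ is canonical.

Take flat sections with coefficients in $K$ and invert $\hbar$. We get a skew field $\widehat K_X$, which is $K((\hbar))$ with a star product. An isomorphism of quantizations over any nonempty open set induces an isomorphism of these skew fields. The generic fiber of a quantized line bundle $\LL$ is a one-dimensional left vector space over $\widehat K_X$. For $s,t\in H^0(\XX,\LL)$ with $t\neq0$, define $s/t\in\widehat K_X$ by $s=(s/t)\,t$.

\begin{definition}
The \emph{quantum function field} $K_\hbar(X)\subset\widehat K_X$ is the set of all ratios $s/t$, for all quantized line bundles $\LL$ on $\XX$.
\end{definition}

\begin{proposition}\label{P:field}
The set $K_\hbar(X)$ is a skew field containing $\C((\hbar))$, and the residue field of its $\hbar$-adic valuation is $K$. Let $N$ be a nef and big Cartier divisor, and let $\LL_m$ quantize $mN$. Then every element of $K_\hbar(X)$ is a ratio of sections of $\LL_m$, for all large $m$.
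\end{proposition}
\begin{proof}
Let $\LL$ quantize a Weil divisor $L$, and put $v=N^d/d!>0$. By \cite[1.4.40 and 1.4.41]{La},
$$h^0(X,mN-L)=vm^d+o(m^d),\qquad h^1(X,mN-L)=o(m^d).$$
By \eqref{E:depth} and Lemma~\ref{L:sections}(2), $\Hom(\LL,\LL_m)$ is a free $\C[[\hbar]]$-module of rank $vm^d+o(m^d)$. A nonzero homomorphism is injective and preserves ratios. This proves the last statement.

Let $t$, $t'$ be nonzero sections of $\LL$, $\LL'$. Comparing ranks, we see that for large $m$ the map
$$\Hom(\LL,\LL_m)\oplus\Hom(\LL',\LL_m)\to H^0(\LL_m),\qquad (f,g)\mapsto f(t)-g(t'),$$
is not injective. So there are nonzero $f$, $g$ with $f(t)=g(t')$. For sections $s$ of $\LL$ and $s'$ of $\LL'$ we then have
$$s/t+s'/t'=\big(f(s)+g(s')\big)/f(t),\qquad (s/t)(t'/s')=f(s)/g(s'),$$
where $s'\neq0$ in the second formula. Thus $K_\hbar(X)$ is closed under sums and products. It clearly contains $\C((\hbar))$ and is closed under inverses. Finally, if $N$ is ample and $m$ is large, all sections of $mN$ lift to $\LL_m$. So the residue field is all of $K$.
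\end{proof}

\subsection{Invariance under flops}
\begin{proposition}\label{P:flopinv}
Let $Y\to Z\leftarrow Y^+$ be a flop between good models. There is an isomorphism $\qa_Y\cong\qa_{Y^+}$, over an open set which is big in both models, that identifies $K_\hbar(Y)$ with $K_\hbar(Y^+)$.
\end{proposition}
\begin{proof}
Remove from $Z$ the locus over which the morphisms are not isomorphisms. Remove also the images of $Y\setminus Y^\circ$ and of $Y^+\setminus(Y^+)^\circ$. The remaining open set has complement of codimension at least three in $Z$, and it is big in $Y$ and in $Y^+$. Its orbifold $\VV$ is open in the orbifolds of both models. Since $Z$ is Cohen--Macaulay,
$$H^1(\VV,\OO)=H^1(Z,\OO)=0 .$$
By Lemma~\ref{L:glue}(2), $\qa_Y$ and $\qa_{Y^+}$ are isomorphic over $\VV$. For the same reason, the quantizations of a Weil divisor on $Y$ and of its transform on $Y^+$ are isomorphic over $\VV$. By Lemma~\ref{L:sections}(1) they have the same global sections, and hence the same ratios.
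\end{proof}

\subsection{Invariance under morphisms}
When divisors are contracted, $H^1(\OO)$ of the common open set no longer vanishes. We will show instead that the obstruction classes are killed by the de Rham differential, and apply the following lemma.

\begin{lemma}\label{L:deRham}
Let $B$ be a smooth affine variety with a simple normal crossings divisor $D$, and let $Z\subset B$ be closed of codimension at least two. Then
$$d:H^1(B\setminus Z,\OO)\to H^1\big(B\setminus Z,\Omega^1(\log D)\big)$$
is injective.
\end{lemma}
\begin{proof}
As $B$ is affine, this map is the differential $E_1^{0,2}\to E_1^{1,2}$ of the spectral sequence
$$E_1^{p,q}=H^q_Z\big(B,\Omega^p(\log D)\big)\ \Longrightarrow\ \mathbb H^{p+q}_Z\big(B,\Omega^\bullet(\log D)\big).$$
By depth, $E_1^{p,q}=0$ for $q<2$. So the kernel is $\mathbb H^2_Z(B,\Omega^\bullet(\log D))$. The logarithmic de Rham complex computes the singular cohomology of the complement of $D$, both on $B$ and on $B\setminus Z$ \cite{De}. Hence the kernel is $H^2_{Z\setminus D}(B\setminus D,\C)$. This group vanishes because $Z\setminus D$ has real codimension at least four.
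\end{proof}

\begin{proposition}\label{P:morphism}
Let $\rho:Y\to X$ be a birational morphism from a good model to a regular model. There is an isomorphism $\qa_Y\cong\qa_X$, over a big open subset of $X$, that identifies $K_\hbar(Y)$ with $K_\hbar(X)$.
\end{proposition}
\begin{proof}
Let $X_0\subset X_\snc$ be the open set over which $\rho$ is an isomorphism, and put $Z=X_\snc\setminus X_0$. This has codimension at least two. Since $X$ is regular, $H^1(X_\snc,\OO)=0$. Cover $X_\snc$ by affine open sets $B$ of the following kind. The components $D_1,\dots,D_r$ of the boundary which meet $B$ have equations $z_1,\dots,z_r$ on $B$, and there are functions $z_{r+1},\dots,z_d$ such that
\begin{equation}\label{E:frame}
d\log z_1,\dots,d\log z_r,\ dz_{r+1},\dots,dz_d
\end{equation}
is a frame of $\Omega^1(\log D)$. By the Leray sequence of $X_0\subset X_\snc$, a class in $H^1(X_0,\OO)$ is zero as soon as it is zero on every $B\setminus Z$. Let $\YY_B$ be the part of the orbifold of $Y$ lying over $B$.

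\smallskip
\noindent\textbf{Step 1}: \emph{Lifting the coordinates.} Let $\widetilde D_i$ be the strict transform of $D_i$. Both models have rational singularities, so $R^1\rho_*\OO_Y=0$. Over $B$ we have $\rho_*\OO_{\widetilde D_i}=\OO_{D_i}$, because $D_i$ is smooth there. Hence $\rho_*\OO_Y\to\rho_*\OO_{\widetilde D_i}$ is onto, and $R^1\rho_*\OO_Y(-\widetilde D_i)=0$ over $B$. By \eqref{E:depth},
\begin{equation}\label{E:relative}
H^1(\YY_B,\OO)=H^1\big(\YY_B,\OO(-\widetilde D_i)\big)=0 .
\end{equation}
So each $z_i$ lifts to a section $s_i$ over $\YY_B$. It is a section of $\A_Y(-\widetilde D_i)$ if $i\leq r$, and of $\A_Y$ if $i>r$.

\smallskip
\noindent\textbf{Step 2}: \emph{Comparing the quantizations.} Choose isomorphisms $g_\alpha:\qa_Y\to\qa_X$ on the members of a finite affine covering of $X_0$. Suppose that all $g_\alpha g_\beta^{-1}$ lie in $1+\hbar^k\A_X$, which is true for $k=1$. The coefficients $o_{\alpha\beta}$ of $\hbar^k$ define a class $o\in H^1(X_0,\OO)$. We claim that $o=0$.

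Fix $B$ and an index $i$. Let $\Delta=-D_i$ if $i\leq r$, and $\Delta=0$ otherwise. By Proposition~\ref{P:Fedosov}(3),
$$g_\alpha(s_i)-g_\beta(s_i)\equiv\hbar^{k+1}\{o_{\alpha\beta},z_i\}\pmod{\hbar^{k+2}\A_X(\Delta)}.$$
In particular the $g_\alpha(s_i)$ glue to a section of $\A_X(\Delta)/\hbar^{k+1}$ over $B\setminus Z$. By Lemma~\ref{L:sections}(1) it extends to $B$. As $B$ is affine, it then lifts to a section $s'_i$ of $\A_X(\Delta)$. Write $g_\alpha(s_i)-s_i'=\hbar^{k+1}b_\alpha$. Reducing the $b_\alpha$ modulo $\hbar$ shows that $\{o_{\alpha\beta},z_i\}$ is a coboundary with values in $\OO(\Delta)$.

It follows that the restriction of $o$ to $B\setminus Z$ is killed by the Hamiltonian vector fields of the forms \eqref{E:frame}. These fields form a frame of the logarithmic tangent bundle, because $\omega$ is nondegenerate. So $do=0$ on $B\setminus Z$, and the restriction of $o$ vanishes by Lemma~\ref{L:deRham}. This holds for every $B$, which proves the claim.

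We can therefore correct the $g_\alpha$ by elements of $1+\hbar^k\A_X$ and increase $k$. In the limit we obtain an isomorphism $\qa_Y\cong\qa_X$ over $X_0$.

\smallskip
\noindent\textbf{Step 3}: \emph{Comparing the skew fields.} Let $H$ be an ample Cartier divisor on $X$. Let $\LL^X_m$ quantize $mH$, and let $\LL^Y_m$ quantize $m\rho^*H$. We may assume that $H$ is trivial on each $B$. By \eqref{E:relative}, a generator of $\OO(mH)$ on $B$ lifts to a generator of $\LL^Y_m$ on $\YY_B$. The transition functions between these generators, restricted to $X_0$, are units of $\A_X$, and they extend across $Z$. So $\LL^Y_m|_{X_0}$ extends to a quantization of $mH$ on $X_\snc$. By Lemma~\ref{L:glue}(2), this extension is isomorphic to $\LL^X_m$.

Restricting sections to $X_0$ and extending them now gives a map $H^0(\LL^Y_m)\to H^0(\LL^X_m)$ which preserves ratios. For large $m$ we have $H^1(Y,m\rho^*H)=H^1(X,mH)=0$. Then the map reduces modulo $\hbar$ to the identity of $H^0(X,mH)$, so it is bijective. The divisors $H$ and $\rho^*H$ are nef and big, and we conclude by Proposition~\ref{P:field}.
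\end{proof}

\subsection{Birational invariance}
\begin{theorem}\label{T:main}
Let $(K,\omega)$ be a log symplectic field satisfying \eqref{E:hyp}. For any two regular models $X$, $X'$ there is a canonical isomorphism of skew fields over $\C((\hbar))$,
$$\iota_{X,X'}:K_\hbar(X)\to K_\hbar(X').$$
It preserves the $\hbar$-adic valuation and induces the identity on $K$. Moreover,
$$\iota_{X',X''}\circ\iota_{X,X'}=\iota_{X,X''}.$$
\end{theorem}
\begin{proof}
Write $X\geq X'$ if every prime divisor of $X'$ is a divisor of $X$. We treat this case first. Take $Y\to X$ and $Y'\to X'$ as in Proposition~\ref{P:flops}. Apply Proposition~\ref{P:morphism} to these two morphisms, and Proposition~\ref{P:flopinv} to each flop in the chain. By composition we obtain an isomorphism
$$\qa_X\cong\qa_Y\cong\qa_{Y'}\cong\qa_{X'}$$
which identifies $K_\hbar(X)$ with $K_\hbar(X')$. Every divisor of $X'$ lies on all the models involved. So this isomorphism is defined over a big open subset of $X'$. By \eqref{E:rigid}, an isomorphism over such a set is unique up to a scalar. Hence the induced map $\iota_{X,X'}$ is independent of all choices. The same uniqueness gives the composition rule when $X\geq X'\geq X''$.

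In general, by Corollary~\ref{C:regular}, any finitely many regular models admit a regular model $X_1$ which is $\geq$ each of them. Choose one for $X$ and $X'$, and set
$$\iota_{X,X'}=\iota_{X_1,X'}\circ\iota_{X_1,X}^{-1}.$$
Two choices of $X_1$ give the same map, as one sees by passing to a regular model above both. The composition rule follows by choosing $X_1$ above all three models. The statements on the valuation and on $K$ follow from Proposition~\ref{P:Fedosov}(4).
\end{proof}

We may now write $K_\hbar$ for the quantum function field of any regular model.

\begin{corollary}\label{C:action}
The assignment $(K,\omega)\mapsto K_\hbar$ is functorial for isomorphisms of log symplectic fields satisfying \eqref{E:hyp}. In particular, the group of birational symplectomorphisms of any model acts on $K_\hbar$ by $\C((\hbar))$-automorphisms, and this action lifts its action on $K$.
\end{corollary}
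\begin{proof}
An isomorphism of log symplectic fields carries regular models to regular models. It carries along their canonical sheaves $\A_X$ and the canonical maps $\iota_{X,X'}$.
\end{proof}

\section{Examples}\label{S:examples}

In this section we relate $K_\hbar$ to more familiar algebras, and we give examples which have no toric model.

\begin{example}[Ample boundary]\label{Ex:ample}
Let $X$ be a regular model with an effective ample Cartier divisor $\Delta$ supported on its boundary. The algebra
$$R=\bigcup_{m\geq0}H^0\big(\XX,\A_X(m\Delta)\big)$$
deforms the ring of functions on $X\setminus\Delta$, and it is filtered by free $\C[[\hbar]]$-modules of finite rank. This is the kind of deformation considered in \cite{Ko1}. The module $\A_X(m\Delta)$ quantizes $m\Delta$. So by Proposition~\ref{P:field}, $K_\hbar$ is the skew field of fractions of $R$. Theorem~\ref{T:main} says that two such algebras have isomorphic skew fields whenever the varieties are birationally symplectomorphic.
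\end{example}

\begin{example}[Symmetric powers]
Let $S$ be a smooth projective rational surface with a $2$-form whose divisor is $-C$, for a reduced curve $C$ with at most nodes. The quotient map $S^n\to S^n/\mathfrak S_n$ is \'etale in codimension one. So the symmetric power is a log symplectic variety. It is singular for $n>1$. It is unirational, hence satisfies \eqref{E:hyp}. Corollary~\ref{C:action} quantizes all its birational symplectomorphisms, whether or not they come from $S$.

Take for $C$ a smooth cubic in $S=\mathbb P^2$. The boundary of the symmetric power is then birational to $C\times S^{n-1}/\mathfrak S_{n-1}$, which is not rational. On the other hand, all lc places of a toric pair are toric divisors, and so are rational. Therefore this field has no toric model.
\end{example}

When a toric model does exist, the theorem computes the quantum function field of every other model. In other words, the Poisson form of the Gelfand--Kirillov property implies its quantum form.

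\begin{corollary}
Let $X$ be a regular log symplectic variety. Suppose that $\C(X)=\C(x_1,\dots,x_d)$, where $\{x_i,x_j\}=\lambda_{ij}x_ix_j$ with $\lambda_{ij}\in\C$. Then $K_\hbar(X)$ is the skew field of fractions of the quantum torus over $\C((\hbar))$ with relations $\hat x_i\hat x_j=e^{\hbar\lambda_{ij}}\hat x_j\hat x_i$.
\end{corollary}
\begin{proof}
A smooth projective toric compactification of the torus with coordinates $x_i$ is a regular model. By Theorem~\ref{T:main} we may replace $X$ by it. Constant combinations of the $d\log x_i$ give a global closed symplectic frame, and $\gamma=\gamma_1$ is a global Fedosov form. Let $\upsilon_i\in W$ be the linear element corresponding to $d\log x_i$. For $m\in\Z^d$, the flat section lifting the monomial $x^m$ is $\hat x^m=x^m\exp(\sum m_i\upsilon_i)$. These sections satisfy the relations of the quantum torus. For a toric divisor $\Delta$, the module $H^0(\A_X(\Delta))$ is spanned by the $\hat x^m$ with $x^m\in H^0(\OO(\Delta))$. Now apply Example~\ref{Ex:ample}.
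\end{proof}

\appendix

\section{Proof of Theorem \ref{T:local}}\label{A:local}

Let $T\subset X$ be a subvariety of codimension at most three. We show that the description in (1) holds at all points of a dense Zariski open subset of $T$. This suffices: apply it to the components of $X\setminus X_\snc$, and then to the components of codimension three of what remains. Let $D_1,\dots,D_r$ be the components of $D$ which contain $T$.

\smallskip
\noindent$\bullet$ Suppose that $r=0$. The interior $X\setminus D$ is klt. By the extension theorem, $\omega$ is regular on a resolution of it, so it has symplectic singularities. By \cite[Theorem 2.3]{Kal}, it is stratified by smooth symplectic varieties, and along each stratum it is locally the product of the stratum and a symplectic singularity. The strata have even codimension, and the symplectic surface singularities are the Du Val singularities. So outside codimension four, the interior is locally the product of a manifold and a smooth or Du Val surface. This has the required form.

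\smallskip
\noindent$\bullet$ Suppose that $r\geq1$. Near the generic point of $T$, take successive index one covers for the $D_i$. We get a finite cover $B$, \'etale over the snc locus, on which the preimage of $D_i$ has an equation $z_i$. The pair on $B$ is again dlt. By \cite[4.16 and 4.19]{Kol}, near the general points over $T$, the locus
$$S=\{z_1=\dots=z_r=0\}$$
is normal and klt of codimension $r$. These equations define it as a reduced scheme, since $B$ is Cohen--Macaulay and is snc at the generic points of $S$. The residue of $\omega^n$ trivializes $K_S$, so $S$ has canonical singularities.

If $S$ is smooth at a point over $T$, then $B$ is smooth there and its boundary has normal crossings. This is so over the general point of $T$ unless $r=1$ and $T$ has codimension three.

\smallskip
\noindent$\bullet$ In that remaining case write $z=z_1$. By \cite[Corollary 1.14]{Re}, at a general point over $T$, the germ of $S$ is the product of a manifold and a smooth or Du Val surface. The residue of $\omega$ is a closed holomorphic $1$-form on the smooth locus of $S$, whose local fundamental group is finite. So this residue is $df$ for a holomorphic function $f$ on the germ of $S$. Extend $f$ to the germ of $B$.

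On the snc locus of $B$, define a logarithmic vector field $\theta$ by $\omega(\theta,\cdot\,)=df$. The restriction of $\omega(z\partial_z,\cdot\,)$ to $S$ is the residue of $\omega$. Hence $\theta-z\partial_z$ is $z$ times a logarithmic vector field. It follows that $\theta'=\theta/z$ is a holomorphic vector field with $\theta'(z)=1$ on $S$. By normality it extends to a derivation of the germ of $B$. Its flow identifies this germ with the product of $S$ and a disc, the boundary being $S\times\{0\}$. So $B$ has a smooth local cover, \'etale in codimension one, on which the boundary is smooth.

\smallskip
Whenever $r\geq1$, we have thus found a smooth germ which covers the germ of $X$, is \'etale over it in codimension one, and has normal crossings boundary. A smooth germ stays simply connected when a subset of codimension two is removed. So this cover is Galois, and (1) follows.

For (2), let $T\subset D$ have codimension two. If $r=2$, then $T$ is an lc center, and so it meets $X_\snc$. If $r=1$, take a presentation $B/\Gamma$ at a general point of $T$. The group $\Gamma$ fixes the preimage of $T$ pointwise and preserves the boundary. So each of its elements acts, in suitable coordinates, by
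$$(z,w,w_3,\dots,w_d)\mapsto(\lambda z,\mu w,w_3,\dots,w_d),$$
where the boundary is $z=0$. It preserves $\omega^n$, which is a unit times $d\log z\wedge dw\wedge dw_3\wedge\dots\wedge dw_d$. Therefore $\mu=1$. The action is free in codimension one, so $\lambda=1$ too. Thus $\Gamma$ is trivial and $T$ meets $X_\snc$. \qed

\section{Proof of Proposition \ref{P:Fedosov}}\label{A:Fedosov}

The operator $\delta$ is the $\OO[[\hbar]]$-linear de Rham differential in the variables $y$. It lowers the degree by one, it is exact on forms of positive degree, and its kernel on $W$ is $\OO[[\hbar]]$. The same holds after tensoring with $\OO(\Delta)$. The operator $\nabla+\delta$ does not lower the degree.

\smallskip
\noindent(1) Let $\gamma=\gamma_1+\cdots$ be any form, and let $R$ be the left side of \eqref{E:MC} minus its right side. Then $R$ has degree at least one. The Bianchi identity and $d\omega=0$ give $\nabla R=0$. So the lowest term of $R$ is $\delta$-closed, and it equals $\delta\beta$ for some $\beta$ of degree at least two. Replacing $\gamma$ by $\gamma+\beta$ removes this term. By iteration we obtain a Fedosov form.

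The gauge transformation $\exp(\eta/\hbar)$ acts by
\begin{equation}\label{E:gauge}
\gamma\mapsto\gamma-\frac{e^{\ad}-1}{\ad}\,\nabla\eta,\qquad\text{where }\ad=\hbar^{-1}[\eta,\cdot\,].
\end{equation}
Let $\gamma$ and $\gamma'$ be Fedosov forms. Subtracting their equations shows that the lowest term of $\gamma'-\gamma$ is $\delta$-closed. So it equals $\delta\eta$ for some $\eta$ of degree at least three. By \eqref{E:gauge}, applying $\exp(\eta/\hbar)$ to $\gamma$ removes this term. Again we iterate.

\smallskip
\noindent(2) and (3) Let $f\in\OO(\Delta)[[\hbar]]$. Since $\nabla^2=0$, the lowest term of $\nabla f$ is $\delta$-closed. It can be removed by adding to $f$ a term which vanishes at $y=0$. By iteration we obtain a flat section with value $f$ at $y=0$. It is unique, because the lowest term of a flat section is killed by $\delta$ and so is independent of $y$. For $f\in\OO(\Delta)$ this section is
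$$f+\sum_a e_a(f)\,y^a+(\text{terms of degree}\geq2).$$
Evaluating Moyal products at $y=0$ now gives the product modulo $\hbar$ and the commutator modulo $\hbar^2$. By completeness, a lift of a local generator of $\OO(\Delta)$ freely generates $\A(\Delta)$.

\smallskip
\noindent(4) A gauge transformation does not change the term of degree zero of a section, which is its class modulo $\hbar$. The operator applied to $\nabla\eta$ in \eqref{E:gauge} is invertible. So $\exp(\eta/\hbar)$ fixes $\gamma$ exactly when $\eta$ is flat. By (2), the flat sections of degree at least three are the elements of $\hbar^2\A$. Hence the stabilizer is $\exp(\hbar\A)=1+\hbar\A$. \qed

\begin{thebibliography}{BCHM}

\bibitem[BZ]{BZ} A. Berenstein, A. Zelevinsky, \emph{Quantum cluster algebras}, Adv. Math. 195 (2005).

\bibitem[BK]{BK} R. Bezrukavnikov, D. Kaledin, \emph{Fedosov quantization in algebraic context}, Mosc. Math. J. 4 (2004).

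\bibitem[Bi]{Bi} C. Birkar, \emph{Existence of log canonical flips and a special LMMP}, Publ. Math. IH\'ES 115 (2012).

\bibitem[BCHM]{BCHM} C. Birkar, P. Cascini, C. Hacon, J. McKernan, \emph{Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. 23 (2010).

\bibitem[BPW]{BPW} T. Braden, N. Proudfoot, B. Webster, \emph{Quantizations of conical symplectic resolutions I: local and global structure}, Ast\'erisque 384 (2016).

\bibitem[De]{De} P. Deligne, \emph{\'Equations diff\'erentielles \`a points singuliers r\'eguliers}, Lecture Notes in Math. 163, Springer, 1970.

\bibitem[Fe]{Fe} B. Fedosov, \emph{A simple geometrical construction of deformation quantization}, J. Differential Geom. 40 (1994).

\bibitem[FG]{FG} V. Fock, A. Goncharov, \emph{Cluster ensembles, quantization and the dilogarithm}, Ann. Sci. \'Ec. Norm. Sup\'er. 42 (2009).

\bibitem[GKKP]{GKKP} D. Greb, S. Kebekus, S. Kov\'acs, T. Peternell, \emph{Differential forms on log canonical spaces}, Publ. Math. IH\'ES 114 (2011).

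\bibitem[Kal]{Kal} D. Kaledin, \emph{Symplectic singularities from the Poisson point of view}, J. Reine Angew. Math. 600 (2006).

\bibitem[Kaw]{Kaw} Y. Kawamata, \emph{Flops connect minimal models}, Publ. Res. Inst. Math. Sci. 44 (2008).

\bibitem[Kol]{Kol} J. Koll\'ar, \emph{Singularities of the minimal model program}, Cambridge Tracts in Math. 200, 2013.

\bibitem[KM]{KM} J. Koll\'ar, S. Mori, \emph{Birational geometry of algebraic varieties}, Cambridge Tracts in Math. 134, 1998.

\bibitem[Ko1]{Ko1} M. Kontsevich, \emph{Deformation quantization of algebraic varieties}, Lett. Math. Phys. 56 (2001).

\bibitem[Ko2]{Ko2} M. Kontsevich, \emph{Holonomic $\mathcal D$-modules and positive characteristic}, Jpn. J. Math. 4 (2009).

\bibitem[La]{La} R. Lazarsfeld, \emph{Positivity in algebraic geometry I}, Springer, 2004.

\bibitem[Lo]{Lo} I. Losev, \emph{Deformations of symplectic singularities and orbit method for semisimple Lie algebras}, Selecta Math. 28 (2022).

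\bibitem[Na]{Na} Y. Namikawa, \emph{Flops and Poisson deformations of symplectic varieties}, Publ. Res. Inst. Math. Sci. 44 (2008).

\bibitem[NT]{NT} R. Nest, B. Tsygan, \emph{Deformations of symplectic Lie algebroids, deformations of holomorphic symplectic structures, and index theorems}, Asian J. Math. 5 (2001).

\bibitem[PV]{PV} D. Presotto, M. Van den Bergh, \emph{Noncommutative versions of some classical birational transformations}, J. Noncommut. Geom. 10 (2016).

\bibitem[Ra]{Ra} E. Rains, \emph{The birational geometry of noncommutative surfaces}, arXiv:1907.11301.

\bibitem[Re]{Re} M. Reid, \emph{Canonical 3-folds}, Journ\'ees de G\'eom\'etrie Alg\'ebrique d'Angers, Sijthoff \& Noordhoff, 1980.

\bibitem[VdB]{VdB} M. Van den Bergh, \emph{Blowing up of non-commutative smooth surfaces}, Mem. Amer. Math. Soc. 154 (2001).

\bibitem[Vi]{Vi} A. Vistoli, \emph{Intersection theory on algebraic stacks and on their moduli spaces}, Invent. Math. 97 (1989).

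\end{thebibliography}

\end{document}
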